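\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Pp}{\mathcal P}
\newcommand{\E}{\mathcal E}
\newcommand{\s}{\mathfrak s}
\newcommand{\e}{\mathbf e}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\card}{\operatorname{Card}}

\title{Counting curves of given word length\\ on punctured surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a punctured surface whose Teichm\"uller space has dimension $h\geq4$, we give an asymptotic formula for the number of closed curves of a prescribed topological type, simple or not, whose word length is exactly $n$. The main term is a finite sum of shifted Jordan totients $J_{h-1}(n-d)$ with periodic coefficients. We derive it from the joint equidistribution of the two ends of the divergent Teichm\"uller geodesics of a single complexity.\footnote{{\bf Keywords:} counting, word length, mapping class group, divergent geodesic, quadratic differential, circle method. {\bf AMS codes:} 57K20, 32G15, 37D40, 11P55.}
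\end{abstract}

\section{Introduction}

Let $S$ be a connected oriented surface of genus $g$ with $r\geq1$ punctures, and let $h=6g-6+2r$. Fix a system $\E$ of disjoint ideal arcs that cuts $S$ into discs. The {\it word length} of a closed curve $\ga$ is
\[
\ell(\ga)=\sum_{e\in\E}i(\ga,e)\,,
\]
where $i$ is the geometric intersection number. When there is only one disc, the loops dual to $\E$ form a basis of the free group $\pi_1(S)$, and $\ell(\ga)$ is the length of the cyclically reduced word of $\ga$. The standard bases arise in this way. In this paper, we count the curves of a given topological type whose word length equals a given large integer.

The number of curves of a given type and of length {\it at most} $L$ is asymptotic to a multiple of $L^h$. This is due to Mirzakhani \cite{Mir08,Mir16} for hyperbolic lengths, see also \cite{ES}, and to Erlandsson \cite{Erl} and Erlandsson, Parlier and Souto \cite{EPS} for word lengths. Power saving error terms on closed hyperbolic surfaces are given in \cite{EMM,AH}. A formula with a smooth main term cannot isolate one value of $\ell$, since the counting function has jumps of order $L^{h-1}$. The count for one length was taken up by Chas \cite{Cha}, who proved and conjectured formulas involving Euler's totient on the once-punctured torus. See \cite{FL,BFL} for later exact counts on that surface, where $h=2$. For $h\geq4$, we know of no asymptotic formula for one length in the literature, even for simple curves.

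Curves are unoriented and taken up to free homotopy. A {\it curve system} is a nonempty finite family of noncontractible, nonperipheral closed curves, which may cross themselves and each other. Let $\Ga$ be the pure mapping class group of $S$. For a curve system $\ga_0$, let
\[
N_{\ga_0}(n)=\card\{\ga\in\Ga\ga_0:\ell(\ga)=n\}\,.
\]
Jordan's totient is $J_k(n)=n^k\prod_{p\mid n}(1-p^{-k})$, and $J_1=\varphi$ is Euler's.

\medskip\noindent{\bf Example.} On the once-punctured torus, for odd $n\geq5$, there are $4\varphi(n)$ oriented primitive simple curves of word length $n$, and $8\varphi(n-4)$ oriented primitive curves of word length $n$ with one self-intersection \cite{Cha,FL}. The shift $4$ is the length of the peripheral curve. In genus $2$ with one puncture and the standard basis, that length is $8$. For every type, the theorem below then gives a finite sum $\sum_ja_j(n)J_7(n-8j)$ with periodic coefficients, up to an error $o(n^7)$.

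\begin{theo}\label{theo:main}
Assume that $h\geq4$, and let $\ga_0$ be a curve system. There exist a finite set $D\subset\NN$ and periodic functions $a_d:\NN\to[0,+\infty[$ for $d\in D$, not all zero, such that, as $n\to+\infty$,
\[
N_{\ga_0}(n)=\sum_{d\in D}a_d(n)\,J_{h-1}(n-d)+o(n^{h-1})\,.
\]
Every $d\in D$ is the word length of a possibly empty union of peripheral curves. If $\ga_0$ has no crossing, then we may take $D=\{0\}$.
\end{theo}

Equation \eqref{eq:final} expresses the main term through volumes and local densities. Since $J_{h-1}(n)\asymp n^{h-1}$, and since the curves with $k$ self-intersections form finitely many $\Ga$-orbits, we obtain the following.

\begin{coro}
Assume that $h\geq4$. For every $k$, a formula of the same form holds for the number of nonperipheral curves with exactly $k$ self-intersections and word length $n$. For this count and for $N_{\ga_0}$, there is a modulus such that, along each residue class, the count is either $\asymp n^{h-1}$ or $o(n^{h-1})$.
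\end{coro}

The second case does occur: a curve that is null-homologous modulo $2$ has even word length. We do not treat closed surfaces or arbitrary generating sets, and we obtain no rate in the error term.

The idea of the proof comes from the work of Parkkonen, Paulin and Sayous \cite{PPS} on divergent geodesics in negative curvature. They sort these geodesics by the pair of ends they join and by the length of their compact core. In trees, they cut the core at an intermediate vertex, so that the count factors over the two halves. We make this cut in the moduli space of quadratic differentials. A long curve gives a divergent Teichm\"uller geodesic, with one end determined by $\ell$ and the other by the type of the curve. At the cut, the two halves are recorded by two lattice vectors $x$ and $y$, and prescribing the length becomes one bilinear equation $\omega(x,y)=n$. The circle method treats this equation with very little information on either half. Cutting an orbit in order to create a bilinear form is also a main tool of Bourgain and Kontorovich \cite{BK}.

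The reduction from curves with crossings to multicurves is made in Section \ref{sec:curves}. It follows an idea of Erlandsson and Souto \cite{ES}, but it has to cover every curve, since an exceptional set of density zero could contain all the curves of one length. In Section \ref{sec:div} we study each half separately, using the ergodic argument of Delecroix, Goujard, Zograf and Zorich \cite{DGZZ} on congruence covers. The halves are put together in Section \ref{sec:equi}, and Theorem \ref{theo:main} is deduced in Section \ref{sec:count}. We assume from now on that $h\geq4$.

\section{Background on laminations and quadratic differentials}\label{sec:back}

We refer to \cite{FLP,PH} for the following facts. Let $\ML$ be the space of nonzero compactly supported measured laminations of $S$. A {\it multicurve} is an integral point of $\ML$, and a {\it cone} is a subset invariant under scaling. The Thurston measure $\mu$ is the scaling limit of the counting measure on multicurves. The function $\ell$ is continuous, positive and homogeneous on $\ML$, with compact level sets. In normal coordinates, $\ML$ is a finite union of rational polyhedral cones of dimension $h$ on which $\ell$ is linear. For every multicurve $w$, the function $i(w,\cdot)$ is piecewise linear. Almost every $\lambda\in\ML$ is maximal, minimal and uniquely ergodic \cite{Mas}, and then $i(\lambda,\lambda')=0$ only if $\lambda'$ is proportional to $\lambda$.

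\begin{lemm}\label{lem:ML}
(1) If $w\neq w'$ are multicurves or zero, then the cone where $i(w,\cdot)=i(w',\cdot)$ is null.

(2) Let $f$ be a locally constant function on an open cone $\Omega\subset\ML$ of full measure. There is an open cone $\Omega'\subset\Omega$ of full measure, invariant under the mapping classes preserving $f$, with the following property. For every compact $K\subset\Omega'$, there exists $\eta>0$ such that if $\lambda\in K$ and $i(\lambda,\lambda')\leq\eta\,\ell(\lambda')$, then $\lambda'\in\Omega$ and $f(\lambda')=f(\lambda)$.
\end{lemm}

\begin{proof}
(1) Otherwise, by piecewise linearity, the two functions agree on a nonempty open cone $U$. Take finitely many simple closed curves whose intersection numbers separate multicurves. A high power $\phi$ of a pseudo-Anosov class with attracting lamination in $U$ sends them all into $U$. Hence $\phi^{-1}w=\phi^{-1}w'$.

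(2) Let $\Omega'$ be the set of $\lambda\in\Omega$ such that every $\lambda'$ with $i(\lambda,\lambda')=0$ lies in $\Omega$ and satisfies $f(\lambda')=f(\lambda)$. It has full measure by unique ergodicity. Its openness and the existence of $\eta$ follow from the continuity of $i$ and the compactness of $\{\ell=1\}$.
\end{proof}

By \cite{HM,GM}, every pair $(\lambda,\lambda')\in\ML^2$ that fills $S$ is the pair of vertical and horizontal laminations of a unique marked integrable quadratic differential $q(\lambda,\lambda')$. Its area is $i(\lambda,\lambda')$, the map $q$ is a homeomorphism onto the nonzero differentials, and the set of differentials with a given vertical lamination is connected. Let $\Q$ be the {\it principal stratum}, where all zeros are simple and every puncture is a simple pole. It is the complement of a proper analytic subset in a connected complex manifold, and $\Ga$ acts properly on it. For a multicurve $w$, let
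\[
\Pp_w=\{\lambda\in\ML:q(w,\lambda)\in\Q\}=\{\lambda\in\ML:q(\lambda,w)\in\Q\}\,.
\]
This open cone contains the maximal minimal laminations, hence has full measure. The stabiliser $\Ga_w$ acts properly on it.

For $q\in\Q$, let $\hat S$ be the double cover on which $\sqrt q$ is defined, and let $\hat\Sigma$ be its set of branch points. The anti-invariant part $\Lambda$ of $H^1(\hat S,\hat\Sigma;\ZZ)$ is a local system of lattices of rank $h$ on $\Q$. The real and imaginary parts $x,y\in\Lambda\otimes\RR$ of the class of $\sqrt q$ are local coordinates, called the {\it periods}. A {\it chart} is a small relatively compact product $U\times V$ of convex open sets in these coordinates, on whose closure some triangulation by saddle connections persists.

In a chart, the vertical lamination depends only on $x$, it is a multicurve exactly when $x\in\Lambda$, and $\mu$ is the Lebesgue measure $dx$ normalised by $\Lambda$. The same holds for the horizontal lamination and $y$. The area is $\omega(x,y)=\frac12\int_{\hat S}x\wedge y$. The form $\omega$ is integral on $\Lambda$, and it becomes unimodular after inverting $2$. The group $\mathrm{SL}_2(\RR)$ acts linearly on $(x,y)$ and preserves $dx\,dy$. The volume $\Vol$ of $\Ga\backslash\{q\in\Q:\text{area}\leq1\}$ is finite \cite{Mas,Vee}. Quotient measures are always defined by partitions of unity, so that points are weighted by the inverse of the order of their stabiliser.

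Let $M\subset\mathrm{Sp}(\Lambda,\omega)$ be the monodromy group of $\Lambda$ over the connected orbifold $\Ga\backslash\Q$. It contains $-1$, given by the rotation of angle $\pi$. A closed geodesic avoiding the singularities has two lifts to $\hat S$. Orient them so that they have the same period. The intersection with their sum is the {\it class} $c\in\Lambda$ of the geodesic, defined up to sign. Shearing its cylinder by a full twist shows that $M$ contains the transvection $t_c:z\mapsto z+\omega(z,c)\,c$.

\begin{lemm}\label{lem:orbit}
Let $w$ be a multicurve. The $M$-orbit $O(w)$ of the period $x$ of $q(w,\lambda)$ does not depend on $\lambda\in\Pp_w$. It contains the period $y$ of $q(\lambda,w)$.
\end{lemm}

\begin{proof}
Write $w=\sum m_jw_j$. Consider the differentials, in any stratum, on which each $w_j$ is represented by a nonsingular closed geodesic making an angle less than $\pi/4$ with the vertical. This set is open, since cylinders persist under small deformations. One of its components $\mathcal U$ contains the connected set of all the $q(w,\lambda)$. The set $\mathcal U\cap\Q$ is connected, as the complement of a proper analytic subset. Orienting the lifts upwards gives classes $c_j$ that are flat sections of $\Lambda$ on $\mathcal U\cap\Q$, and $x=\sum m_jc_j$ at every $q(w,\lambda)\in\Q$. The last claim follows by a rotation of angle $\pi/2$.
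\end{proof}

The next proof uses a classical argument on groups generated by transvections, compare \cite{Jan}.

\begin{lemm}\label{lem:odd}
Let $p$ be an odd prime, $a\geq1$, and $m$ prime to $p$. The elements of $M$ that are trivial modulo $m$ act transitively on the primitive vectors of $\Lambda/p^a\Lambda$.
\end{lemm}

\begin{proof}
We first find classes $c_0,c_1,\dots,c_k$ of closed geodesics that generate $\Lambda$, with $|\omega(c_j,c_0)|\in\{1,2\}$ for $j\geq1$. Take a surface in $\Q$ made of one horizontal cylinder, with class $c_0$. An element $z\in\Lambda$ is given by its values $z_e$ on the horizontal saddle connections and on one saddle connection crossing the cylinder. The only relation is that the sums of the $z_e$ along the top and along the bottom agree, and this common sum is $\pm\omega(z,c_0)$. The lengths and the twist of the surface may be varied without changing this description.

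If $e$ occurs on both sides of the cylinder, then a segment joining its two midpoints closes up to a geodesic crossing only $e$. Suppose that $e$ occurs twice on the top and $e'$ twice on the bottom. Give them lengths close to $1$ and make the other lengths tiny. Let $\alpha_1,\alpha_2$ and $\alpha'_1,\alpha'_2$ be the abscissas of the midpoints of their copies, with $\alpha_2-\alpha_1$ and $\alpha'_2-\alpha'_1$ close to $1$. For some small $s$, the segments from $\alpha'_1$ to $\alpha_1+s$ and from $\alpha'_2$ to $\alpha_2-s$ are parallel. They form a closed geodesic crossing $e$ and $e'$ once each. The classes of these two kinds of geodesics, with $c_0$, have the required properties.

Let $R=\ZZ/p^a\ZZ$. The conjugates of $t_{c_j}$ by powers of $t_{c_0}$ give, modulo $p^a$, the transvections along $c_j+sc_0$ for all $s\in R$. Let $c$ be one of these vectors or $c_0$. Using powers of $t_c$ divisible by $m$, we may move $z$ to any point of $z+Rc$ whenever $\omega(z,c)$ is a unit.

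Let $Z=\{z:\omega(z,c_0)\in R^\times\}$. From $z\in Z$ we can reach $z+Rc_0$. We can also reach $z+tc_j$ if it lies in $Z$: choose $s$ such that $\omega(z,c_j+sc_0)$ is a unit, move along $c_j+sc_0$, and then move back along $c_0$. To join two points of $Z$, write their difference as $\sum t_jc_j$ and add the terms with $j\geq2$ one at a time. Before each addition, add a multiple of $c_1$ so that the points before and after it lie in $Z$. This excludes two residues modulo $p$, so it is possible. Finish along $c_1$ and $c_0$. Lastly, if $z\notin Z$ is primitive, then $\omega(z,c_j)$ is a unit for some $j\geq1$, and we can move to $z+c_j\in Z$.
\end{proof}

\section{Closed curves and multicurves}\label{sec:curves}

For a curve system $\ga$, let $B_\ga$ be the set of isotopy classes of possibly empty unions $v$ of disjoint noncontractible simple closed curves, peripheral ones being allowed, such that $i(v,e)\leq i(\ga,e)$ for every ideal arc $e$. This set is finite, since $v$ is determined by its intersection numbers with the edges of a triangulation.

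Let $A_\ga\subset\ML\cup\{0\}$ be the set of nonperipheral parts of the elements of $B_\ga$. For $w\in A_\ga$, let $d_\ga(w)$ be the largest word length of the peripheral part of an element of $B_\ga$ whose nonperipheral part is $w$. For $\phi\in\Ga$, we have $A_{\phi\ga}=\phi A_\ga$ and $d_{\phi\ga}(\phi w)=d_\ga(w)$.

\begin{prop}\label{prop:res}
Let $\ga_0$ be a curve system. For every $\ga\in\Ga\ga_0$, we have
\begin{equation}\label{eq:max}
\ell(\ga)=\max_{w\in A_\ga}\big(\ell(w)+d_\ga(w)\big)\,.
\end{equation}
One can choose a maximiser $\pi(\ga)\in A_\ga$ so that the fibres of the map $\pi$ on $\Ga\ga_0$ have bounded cardinality.
\end{prop}

\begin{proof}
Complete $\E$ to an ideal triangulation $T$, and fix a complete hyperbolic metric of finite area. Represent $\ga$ by a small generic perturbation of its geodesic, with a number $k$ of crossings that depends only on $\ga_0$. It meets each triangle in {\it normal arcs}, that is, arcs joining distinct sides. Let $v$ be the simple normal curve with the same points on the edges of $T$.

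Any two normal arcs in a triangle end on a common side. Resolve a crossing between them by exchanging their ends on that side. Resolve a self-crossing of an arc by splitting off a loop, and delete the loop. The arcs stay normal, so this process ends with $v$. For any given ideal arc $e$, the perturbation may be assumed to meet the geodesic $e$ minimally, and resolutions add no intersection with $e$. Hence $v\in B_\ga$. Since $\ell(v)=\ell(\ga)$, Equation \eqref{eq:max} follows, and the nonperipheral part $\pi(\ga)$ of $v$ is a maximiser.

The elements of $B_\ga$ have boundedly many components. It therefore remains to bound the number of $\ga$ that give the same $v$.

Suppose that two arcs of $\ga$ in a triangle have linked endpoints. Choose a linked pair whose ends on a common side are as close as possible. An arc ending between these ends would be linked with one of the two, so the ends are adjacent. Exchanging them removes exactly one linked pair. By induction, $\ga$ is obtained from $v$ by at most $k$ transpositions of adjacent strands, performed near the edges of $T$. We record each transposition by a {\it rung}, a short arc joining the two strands. The homotopy class of $\ga$ depends only on the isotopy class of the graph formed by $v$ and the rungs.

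Call {\it gap} a segment of an edge between two consecutive points of $v$. In each triangle, the complement of $v$ consists of rectangles, of pieces at the vertices, and of one central piece. The gaps are chained by the rectangles into maximal {\it bands}. A band either ends on central pieces or is an annulus between two components of $v$, so the number of bands is bounded. Give length $1$ to every normal arc of $v$, and extend each band by $1/3$ at its ends. The rungs in a band are then parametrised by a real number $t$ in an interval. Each endpoint of a rung moves along $v$ at unit speed, and goes at most once around its component.

Choose bands for the $j\leq k$ rungs, which can be done in boundedly many ways. The parameters $(t_1,\dots,t_j)$ range over a box. Two endpoints coincide only on a bounded number of affine hyperplanes. These cut the box into boundedly many convex cells, and on each cell the graph moves by an isotopy. This proves the bound.
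\end{proof}

The next statement is a form of the tropical skein relation, see for instance \cite{MS}.

\begin{lemm}\label{lem:length}
There is a finite set $\mathcal B$ of multicurves such that $2\ell=\max_{\beta\in\mathcal B}i(\beta,\cdot)$ on $\ML$.
\end{lemm}

\begin{proof}
If $e\in\E$ joins distinct punctures, then $2\,i(e,\cdot)=i(\delta,\cdot)$ on $\ML$, where $\delta$ bounds a regular neighbourhood of $e$. If $e$ is a loop, then its neighbourhood is a pair of pants with one puncture and two boundary curves $\delta',\delta''$. Listing the essential arcs in this pair of pants gives $i(e,\cdot)=\max\{i(\delta',\cdot),i(\delta'',\cdot)\}$. Hence $2\ell$ is the maximum of finitely many functions $i(\sigma,\cdot)$, where $\sigma$ is a curve system.

The previous proof, applied to a triangulation containing an ideal arc $e$, shows that $i(\sigma,e)=\max_{v\in B_\sigma}i(v,e)$. Apply this to the images of $e$ by high powers of the Dehn twist along a simple closed curve $\lambda$ that crosses $e$. In the limit, $i(\sigma,\lambda)=\max_{w\in A_\sigma}i(w,\lambda)$. This extends to $\ML$ by density.
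\end{proof}

\section{Generalities on divergent Teichm\"uller geodesics}\label{sec:div}

Let $w',\beta'$ be multicurves with $q(w',\beta')\in\Q$, and let $n=i(w',\beta')$. The differentials $q(w'/X,\beta'/Y)$ with $XY=n$ have area $1$ and form a Teichm\"uller geodesic. It diverges in moduli space, since $w'$ is pinched at one end and $\beta'$ at the other. Its part where $X,Y\geq1$ has length $\log n$ and plays the role of the compact core in \cite{PPS}. We call $n$ its {\it complexity}. We denote by $\Div_n$ the set of $\Ga$-orbits of the pairs $(w',\beta')$ of complexity $n$, counted with multiplicity $1/\card(\Ga_{w'}\cap\Ga_{\beta'})$.

A {\it weight} for a multicurve $w$ is a bounded nonnegative function $G$ on $\Pp_w$, invariant under $\Ga_w$ and under scaling, that is locally constant on an invariant open cone of full measure. We write $G(\phi w;\phi\lambda)=G(\lambda)$ for $\phi\in\Ga$, and $G(w';\cdot)=0$ for $w'\notin\Ga w$. Let
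\[
\mu_w(G)=\int_{\Ga_w\backslash\{\lambda\in\Pp_w\,:\;i(w,\lambda)\leq1\}}G\;d\mu\,.
\]

\begin{lemm}\label{lem:lattice}
Let $\beta$ be a multicurve. There are $O(n^{h-1})$ orbits under $\Ga_\beta$ of multicurves $w'\in\Pp_\beta$ with $i(w',\beta)=n$. Let $\Omega\subset\Pp_\beta$ be an invariant open cone of full measure and $\epsilon>0$. There is a compact set $K_0\subset\Omega$ such that, for large $n$, all but $\epsilon n^{h-1}$ of these orbits meet $nK_0$.

The same statements hold for the multicurves with $\ell(w')=n$ and an open cone of full measure in $\ML$, with no group action.
\end{lemm}

\begin{proof}
The surface $q(\lambda,\beta)$ is a union of horizontal cylinders with prescribed heights. It is described by one of finitely many gluing patterns, the lengths of the horizontal saddle connections, and the twists. Using $\Ga_\beta$, we reduce each twist modulo the circumference. Thus $\Ga_\beta\backslash\Pp_\beta$ is covered by finitely many rational polyhedral cones of dimension $h$ in the coordinate $x$. The area is a linear form, positive on their closures minus the origin. So the slices of area $1$ are compact polytopes of dimension $h-1$, and the points of these polytopes that do not correspond to elements of $\Omega$ form a closed null set. For large $n$, a small neighbourhood of this set contains at most $\epsilon n^{h-1}$ points of $\frac1n\Lambda$. For $\ell$, use normal coordinates instead.
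\end{proof}

The next lemma says that most divergent geodesics are in a compact set at the cut, and that a weight attached to one end depends there on one period only.

\begin{lemm}\label{lem:cut}
Let $F$ be a weight for $\beta$, let $\epsilon>0$ and $R\geq1$. There is a compact set $K\subset\Q$ with the following property. If $XY=n$ and $X,Y$ are large enough, then all but $\epsilon n^{h-1}$ of the $(w',\beta')\in\Div_n$ with $\beta'\in\Ga\beta$ satisfy:

(1) if $Y\leq X$, then $q(w'/X,\beta'/Y)\in\Ga K$;

(2) $F(\beta';\lambda)=F(\beta';w')$ for every $\lambda$ with $i(\lambda,w'/X)\leq R$ and $i(\lambda,\beta'/Y)\geq1/R$.

\noindent The same holds with the two ends exchanged.
\end{lemm}

\begin{proof}
Apply Lemma \ref{lem:ML} (2) to $F$, obtaining $\Omega'$. By Lemma \ref{lem:lattice}, we may assume that $\beta'=\beta$ and that $w'/n$ lies in a fixed compact set $K_0\subset\Omega'$. For $\lambda$ as in (2), we have $i(w'/n,\lambda)\leq R/Y$ and $\ell(\lambda)\gg i(\lambda,\beta)\geq Y/R$. So (2) follows from Lemma \ref{lem:ML} (2).

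For (1), let $u_s$ be the shear $(x,y)\mapsto(x+sy,y)$. We use the nondivergence theorem of Minsky and Weiss \cite[Theo.~6.3]{MW}. There exist $C,\alpha,\rho_0>0$ such that the following holds for every $q$ of area $1$ and every interval $I$. If each saddle connection has length at least $\rho_0$ on $u_tq$ for some $t\in I$, then for $0<\eta<\rho_0$, the set of $t\in I$ such that $u_tq$ has a saddle connection shorter than $\eta$ has measure at most $C\eta^\alpha|I|$.

The shear preserves the horizontal lamination. It defines a flow on $\Pp_\beta$ that preserves $i(\cdot,\beta)$, and whose time-one map permutes the multicurves. Let $K_1=u_{[-1,0]}K_0$, and let $E$ be the set of multicurves $v\in nK_1$ with $i(v,\beta)=n$. We have $\card E\ll n^{h-1}$. Let $q_v=q(v/X,\beta/Y)$, so that $q_{u_jv}=u_{jY/X}\,q_v$ for $j\in\ZZ$.

A saddle connection with holonomy $(a,b)$ on $q(v/n,\beta)$ has horizontal holonomy $Y(a+sb)$ on $u_{sY^2}q_v$. Since $K_1$ is compact, $|(a,b)|\gg1$. Hence the theorem applies to $q_v$ and $I=[0,Y^2]$ when $Y$ is large. The times $jY/X$ for $0\leq j<n$ cut $I$ into $n$ intervals of equal length at most $1$. Therefore at most $C\eta^\alpha n$ of the surfaces $q_{u_jv}$ have a saddle connection shorter than $\eta/2$.

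For each of the $n$ values of $j$, every $w'\in nK_0$ of complexity $n$ is of the form $u_jv$ with $v\in E$. So $q_{w'}$ has such a saddle connection for at most $C\eta^\alpha\card E$ multicurves $w'$. The surfaces of area $1$ in $\Q$ without such a saddle connection form a compact set modulo $\Ga$. Taking $\eta$ small proves (1).
\end{proof}

Fix a multicurve $w$, and let $O_m$ be the image of $O(w)$ in $\Lambda/m\Lambda$. Given a chart $U\times V$ and $x\in\Lambda\cap LU$, let $w_x$ be the multicurve such that $w_x/L$ has coordinate $x/L$.

\begin{prop}\label{prop:dens}
Let $G$ be a weight for $w$, let $m\geq1$, and let
\[
\rho_m=\frac{\mu_w(G)}{\Vol}\;\frac{m^h}{\card O_m}\;\mathbf 1_{O_m}\,,
\]
seen as a periodic function on $\Lambda$. Then $\rho_m\leq\sup G$. Let $U\times V$ be a chart and let $\lambda_0$ be the lamination of a point of $V$. For all $b\in\Lambda$ and $f\in C_c(U)$, as $L\to+\infty$, we have
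\[
\sum_{x\equiv b\bmod m}\big(G(w_x;\lambda_0)-\rho_m(x)\big)\,f(x/L)=o(L^h)\,.
\]
\end{prop}

\begin{proof}
Let $\widetilde\Q$ be the finite cover of $\Q$ made of the pairs $(q,b)$ with $b\in\Lambda/m\Lambda$. For each pair of multicurves $(w',\beta')$ in $\Q$ with periods $(x,y)$, put a mass $L^{-2h}G(w';\beta')$ at the point $\big(q(w'/L,\beta'/L),\,x\bmod m\big)$. This defines a $\Ga$-invariant measure $\nu_L$ on $\widetilde\Q$.

In a chart, we may replace $G(w';\beta')$ by $G(w';\lambda_0)$ at the cost of an error $o(1)$ in total variation. This follows from Lemma \ref{lem:cut} (2), with the ends exchanged and $X=Y=\sqrt n$, summed over $n\asymp L^2$. After this replacement, the measure is the product of a measure in $(x,b)$ with the normalised counting measure in $y$. Hence every weak-star accumulation point of $\nu_L$ has a density $\rho$ for $dx\,dy$, with $0\leq\rho\leq m^{-h}\sup G$, which is locally independent of $y$.

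In particular, $\rho$ is invariant under the unipotent flow $(x,y)\mapsto(x,y+sx)$. The sets of bounded area in $\Ga\backslash\widetilde\Q$ are $\mathrm{SL}_2(\RR)$-invariant and have finite volume. In a unitary representation of $\mathrm{SL}_2(\RR)$, a vector fixed by a unipotent one-parameter subgroup is fixed by the whole group \cite{Moo}. So $\rho$ is invariant under the rotation of angle $\pi/2$. It is then also locally independent of $x$, hence locally constant. By Lemma \ref{lem:orbit}, it is equal to a constant $\rho_*$ on the component of $\Ga\backslash\widetilde\Q$ where $b\in O_m$, and it vanishes elsewhere.

The $\nu_L$-mass of the part of area at most $1$ in $\Ga\backslash\widetilde\Q$ is a weighted count of the $\beta'\in\Pp_w$ modulo $\Ga_w$ with $i(w,\beta')\leq L^2$. It tends to $\mu_w(G)$. No mass escapes, by Lemmas \ref{lem:lattice} and \ref{lem:cut} (1). Thus $\rho_*\Vol\,\card O_m=\mu_w(G)$. This determines the accumulation point and proves both claims.
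\end{proof}

We can now describe the arithmetic factor. Let $\overline O$ be the closure of $O(w)$ in $\Lambda\otimes\widehat\ZZ$, with its $M$-invariant probability measure. Let $\beta$ be a multicurve and $y\in O(\beta)$.

\begin{lemm}\label{lem:local}
The image of this measure by $\omega(\cdot,y)$ has a continuous density $\s_{w,\beta}$ for the Haar probability measure of $\widehat\ZZ$. The function $n\mapsto n^{h-1}\s_{w,\beta}(n)/J_{h-1}(n)$ is periodic on the positive integers.
\end{lemm}

\begin{proof}
The elements of $O(w)$ are $u$ times primitive vectors, where $u$ is the greatest common divisor of the coefficients of $w$. By Lemma \ref{lem:odd}, we have $\overline O=\prod_p\overline O_p$, where for odd $p$, the set $\overline O_p$ consists of all the vectors $uz$ with $z\in\Lambda\otimes\ZZ_p$ primitive.

Proposition \ref{prop:dens} with $G=1$ gives $\card O_{2^j}\gg2^{jh}$. By transitivity, the fibres of $O_{2^{j+1}}\to O_{2^j}$ all have the same cardinality, which is at most $2^h$. So it is $2^h$ for large $j$, and $\overline O_2$ is open.

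The invariant measure is therefore the product of the normalised Haar measures of the compact open sets $\overline O_p$. Its image has density $\prod_p\s_p$, where each $\s_p$ is locally constant on $\ZZ_p$. For all but finitely many $p$, the set $\overline O_p$ consists of the primitive vectors and $\omega(\cdot,y)$ is a coordinate function. For these $p$,
\[
\s_p(n)=\frac{1-p^{1-h}\,\mathbf 1_{p\mid n}}{1-p^{-h}}\,.
\]
The product converges uniformly, and the result follows.
\end{proof}

\section{Equidistribution of the divergent geodesics of one complexity}\label{sec:equi}

This section is devoted to the following result. It says that the two ends are asymptotically independent, apart from congruences.

\begin{theo}\label{theo:equi}
Let $G$ and $F$ be weights for the multicurves $w$ and $\beta$. As $n\to+\infty$, we have
\[
\sum_{(w',\beta')\in\Div_n}G(w';\beta')\,F(\beta';w')=\Big(\frac{h\,\mu_w(G)\,\mu_\beta(F)}{\Vol}\;\s_{w,\beta}(n)+o(1)\Big)\,n^{h-1}\,.
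\]
\end{theo}

We cut every geodesic at
\[
X=n^{5/7},\qquad Y=n^{2/7}\,,
\]
so that $Y^2=o(X)$ and $X=o(Y^{h-1})$. Let $\e(t)=e^{2\pi it}$. The following estimate requires nothing of the second half.

\begin{lemm}\label{lem:bil}
Let $U,V\subset\RR^h$ be open, with $0\notin V$, and let $\psi\in C_c^\infty(U\times V)$. There exists $C_\psi>0$ with the following property. Let $P\geq2$ be an integer, $m=P!$, and $\Phi_n,\Psi_n:\ZZ^h\to[-1,1]$. Assume that $\sum_{x\equiv b\bmod m}\Phi_n(x)f(x/X)=o(X^h)$ for all $b\in\ZZ^h$ and $f\in C_c(U)$. Then
\[
\limsup_{n\to+\infty}\;n^{1-h}\,\Big|\sum_{\langle x,y\rangle=n}\Phi_n(x)\,\Psi_n(y)\,\psi(x/X,y/Y)\Big|\leq C_\psi\,P^{-1/2}\,.
\]
\end{lemm}

\begin{proof}
Choose $R\geq1$ bounding both variables on the support of $\psi$. Implied constants depend only on $\psi$. We detect the equation by $\int_{\RR/\ZZ}\e(\theta(\langle x,y\rangle-n))\,d\theta$. The {\it major arcs} are the $\theta=a/m+u/n$ with $a\in\ZZ$ and $|u|\leq P$. Let $\mathfrak m$ be their complement.

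On the major arcs, $\e(a\langle x,y\rangle/m)$ depends only on $x$ modulo $m$. The functions $\e(u\langle\cdot,y/Y\rangle)\,\psi(\cdot,y/Y)$ stay in a compact family with a common compact support. Hence the sum over $x$ is $o(X^h)$, uniformly in $y$ and $\theta$. The major arcs have measure at most $2mP/n$, so they contribute $o(X^hY^h/n)=o(n^{h-1})$.

On $\mathfrak m$, we separate the variables of $\psi$ by Fourier inversion in $y$. By the Cauchy-Schwarz inequality, it suffices to prove that
\begin{equation}\label{eq:L2}
\sum_{|x|\leq RX}|Z(x)|^2\ll X^hY^{2h}n^{-2}\,(P^{-1}+o(1))\,,
\end{equation}
where $Z(x)=\int_{\mathfrak m}\sum_{0<|y|\leq RY}\Psi(y)\,\e(\theta(\langle x,y\rangle-n))\,d\theta$ and $|\Psi|\leq1$ is arbitrary. Majorise the indicator of the ball of radius $R$ by a nonnegative Schwartz function whose Fourier transform is supported in the unit ball. By Poisson summation, the left side of \eqref{eq:L2} is $\ll X^h\sum_{y,y'}I(y,y')$, where $I(y,y')$ is the measure of the set of $(\theta,\theta')\in\mathfrak m^2$ such that
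\begin{equation}\label{eq:near}
|\theta y-\theta'y'-z|\leq1/X\quad\text{for some }z\in\ZZ^h\,.
\end{equation}

Suppose that $y$ and $y'$ span a plane $\Pi$, and let $H$ be the covolume of $\Pi\cap\ZZ^h$. In \eqref{eq:near}, the integral vector $z\wedge y\wedge y'$ has norm at most $R^2Y^2/X<1$, so $z\in\Pi$. The map $(\theta,\theta')\mapsto\theta y-\theta'y'$ is a covering from $(\RR/\ZZ)^2$ onto the torus $\Pi/(\Pi\cap\ZZ^h)$, of degree $j=|y\wedge y'|/H$. Hence $I(y,y')\ll1/(X^2H)$. Moreover, $jz\in\ZZ y+\ZZ y'$, so $\theta$ is within $|y'|/(X\,|y\wedge y'|)$ of $\frac1j\ZZ$. If $H\geq R^2Y^2/P$, then $j\leq P$ divides $m$ and this distance is at most $P/n$. In that case $I(y,y')=0$.

By Schmidt's theorem \cite{Sch}, there are $O(T^h)$ rational planes with $H\leq T$. A plane spanned by two integral vectors of norm at most $RY$ contains $O(Y^2/H)$ such vectors. Summing over dyadic ranges of $H<R^2Y^2/P$, the independent pairs contribute to $\sum I(y,y')$ at most a constant times
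\[
X^{-2}\,Y^4\,(Y^2/P)^{h-3}\leq Y^{2h}n^{-2}P^{-1}\,.
\]

If $y$ and $y'$ are multiples of one primitive vector $y_0$, then $z\wedge y_0=0$ in the same way, and $I(y,y')\leq2/(X|y_0|)$. These pairs contribute
\[
\ll\sum_{0<|y_0|\leq RY}\frac{Y^2}{X\,|y_0|^3}\ll\frac{Y^{h-1}}X=o(Y^{2h}n^{-2})\,.
\]
This proves \eqref{eq:L2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:equi}]
We may assume that $F,G\leq1$. Let $m=P!$. Since $O_m$ is $M$-invariant, the value $\rho_m(x)$ at the period $x$ of a pair $(w',\beta')$ is a well-defined function on $\Div_n$.

\medskip\noindent{\bf Step 1.} We compute the sum with $G$ replaced by $\rho_m$.

This is a count of lattice points in $\Ga_\beta\backslash\Pp_\beta$. By Lemma \ref{lem:lattice}, we may work in finitely many charts, in each of which $y\in O(\beta)$ is fixed. Let $\omega(\Lambda,y)=\kappa\ZZ$ with $\kappa\geq1$. The equation $\omega(x,y)=n$ has a solution $x\equiv b\bmod m$ exactly when $\omega(b,y)\equiv n\bmod m\kappa$. Its solutions then form a coset of a lattice in the hyperplane. Their number, weighted by $F$, is $\kappa m^{1-h}$ times the corresponding part of $h\,\mu_\beta(F)\,n^{h-1}$, up to $o(n^{h-1})$. Summing over $b\in O_m$ gives
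\begin{equation}\label{eq:step1}
\sum_{\Div_n}\rho_m(x)\,F(\beta';w')=\Big(\frac{h\,\mu_w(G)\,\mu_\beta(F)}{\Vol}\;\s_m(n)+o(1)\Big)\,n^{h-1}\,,
\end{equation}
where $\s_m(n)$ is $m\kappa$ times the proportion of $b\in O_m$ with $\omega(b,y)\equiv n\bmod m\kappa$. This is the mean of $\s_{w,\beta}$ on $n+m\kappa\widehat\ZZ$. By Lemma \ref{lem:local}, $\s_m$ tends to $\s_{w,\beta}$ uniformly as $P\to+\infty$.

\medskip\noindent{\bf Step 2.} We bound $\Delta_n=\sum_{\Div_n}\big(G(w';\beta')-\rho_m(x)\big)F(\beta';w')$.

Let $\epsilon>0$, and let $K$ be given by Lemma \ref{lem:cut} (1) for $\beta$. Choose finitely many smooth functions $\psi_j\geq0$, each compactly supported in a chart, such that $\sum_j\sum_{\phi\in\Ga}\psi_j\circ\phi$ is at most $1$ and equals $1$ on $\Ga K$. These choices do not depend on $m$. Since $|G-\rho_m|\leq1$, up to an error at most $\epsilon n^{h-1}$, the sum $\Delta_n$ unfolds to
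\[
\sum_j\;\sum_{x,y\in\Lambda\,:\;\omega(x,y)=n}\big(G(w_x;\beta_y)-\rho_m(x)\big)\,F(\beta_y;w_x)\;\psi_j(x/X,y/Y)\,.
\]
Here $q(w_x/X,\beta_y/Y)$ is the point with coordinates $(x/X,y/Y)$ in the $j$-th chart.

Fix a point $q(\lambda_1,\lambda_0)$ of this chart. The hypotheses on $\lambda$ in Lemma \ref{lem:cut} (2) hold for $\lambda_1$, and for $\lambda_0$ with the ends exchanged, with $R$ depending only on the chart. So, with an error $o(n^{h-1})$, we may replace the two factors before $\psi_j$ by
\[
\Phi_n(x)=G(w_x;\lambda_0)-\rho_m(x)\qquad\text{and}\qquad\Psi_n(y)=F(\beta_y;\lambda_1)\,.
\]
By Proposition \ref{prop:dens}, the function $\Phi_n$ satisfies the hypothesis of Lemma \ref{lem:bil}. In a basis of $\Lambda$, we have $\omega(x,y)=\langle x,Wy\rangle$ for a nonsingular integral matrix $W$. We take $Wy$ as the second variable and extend $\Psi_n$ by zero. Lemma \ref{lem:bil} gives
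\[
\limsup_{n\to+\infty}\;n^{1-h}|\Delta_n|\leq\epsilon+C_\epsilon P^{-1/2}\,,
\]
with $C_\epsilon$ independent of $P$. Combining this with \eqref{eq:step1}, and letting $P\to+\infty$ and then $\epsilon\to0$, proves the theorem.
\end{proof}

\section{Counting curves of given word length}\label{sec:count}

We now prove Theorem \ref{theo:main}. Let $\mathcal A$ be a set of representatives for the orbits of the stabiliser of $\ga_0$ in $A_{\ga_0}\smallsetminus\{0\}$, and write $d(w)=d_{\ga_0}(w)$. With $\mathcal B$ as in Lemma \ref{lem:length}, let $C_\beta$ be the set of $\lambda\in\Pp_\beta$ at which $\beta\in\mathcal B$ is the only maximiser of $i(\cdot,\lambda)$. We discard the $\beta$ for which $C_\beta$ is empty. The $C_\beta$ are disjoint open cones, and their union has full measure by Lemma \ref{lem:ML} (1). Let $\Omega'$ be given by Lemma \ref{lem:ML} (2) for the function equal to $\beta$ on $C_\beta$.

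\medskip\noindent{\bf Step 1.} We sort the curve systems according to $\pi(\ga)$.

By Proposition \ref{prop:res}, the difference $\ell(\ga)-\ell(\pi(\ga))$ and the fibres of $\pi$ are bounded. By Lemma \ref{lem:lattice}, we thus have $N_{\ga_0}(n)\ll n^{h-1}$. Moreover, let $\epsilon>0$, and let $K$ be the cone over a large enough compact subset of $\Omega'$, with null boundary. For large $n$, all but $\epsilon n^{h-1}$ of the $\ga\in\Ga\ga_0$ of length $n$ satisfy $\pi(\ga)\in K$. The number of those is
\begin{equation}\label{eq:sort}
\sum_{w\in\mathcal A}\;\sum_{\beta\in\mathcal B}\;\sum_{\substack{w'\in\Ga w\,\cap\,K\cap C_\beta\\ i(w',\beta)=2(n-d(w))}}\nu_w(w')\,,
\end{equation}
where $\nu_w(w')$ is the bounded number of $\ga$ with $\pi(\ga)=w'$ and $(\ga,w')\in\Ga(\ga_0,w)$.

\medskip\noindent{\bf Step 2.} We express $\nu_w$ by a weight.

For $\ga\in\Ga_w\ga_0$ and $\lambda\in\Pp_w$, let
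\[
m_\ga(\lambda)=\max_{v\in A_\ga\smallsetminus\{w\}}i(v,\lambda)\,,\qquad G_w(\lambda)=\card\{\ga\in\Ga_w\ga_0:m_\ga(\lambda)<i(w,\lambda)\}\,.
\]
The numbers $i(v,w)$ for $v\in A_\ga$ are bounded. Since $w$ and $\lambda$ fill $S$, we have $\ell(v)\ll i(v,w)+i(v,\lambda)$, uniformly for $\lambda$ in a compact subset of $\Pp_w$. So by \eqref{eq:max}, only finitely many $\ga$ satisfy $m_\ga\leq2\,i(w,\cdot)$ somewhere on such a subset. Together with Lemma \ref{lem:ML} (1), this shows that the cone
\[
\Omega_w=\{\lambda\in\Pp_w:m_\ga(\lambda)\neq i(w,\lambda)\text{ for all }\ga\in\Ga_w\ga_0\}
\]
is open and has full measure, and that $G_w$ is finite and locally constant on it. Let $K'$ be the $\Ga_w$-invariant cone generated by a compact subset of $\Omega_w$ with null boundary. Then $G_w\mathbf 1_{K'}$ is a weight for $w$. There exists $\eta>0$ such that, for all $\ga\in\Ga_w\ga_0$ and $\lambda\in K'$,
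\begin{equation}\label{eq:gap}
|m_\ga(\lambda)-i(w,\lambda)|\geq\eta\;i(w,\lambda)\,.
\end{equation}

We claim that if $n$ is large, if $w'=\phi w$ occurs in \eqref{eq:sort}, and if $\phi^{-1}\beta\in K'$, then
\[
\nu_w(w')=G_w(\phi^{-1}\beta)\,.
\]
Let $\ga\in\Ga_w\ga_0$. For every nonzero $v\in A_\ga$, the number $i(\phi v,w')$ is bounded, while $w'\in K\cap C_\beta$ has length $n-d(w)$. By Lemma \ref{lem:ML} (2), we have $\phi v\in C_\beta$ for large $n$, hence $2\ell(\phi v)=i(v,\phi^{-1}\beta)$. By \eqref{eq:gap}, the bounded terms $d_\ga(v)$ do not affect the comparison of $w'$ with the other candidates in Equation \eqref{eq:max} for $\phi\ga$. If $m_\ga(\phi^{-1}\beta)<i(w,\phi^{-1}\beta)$, then $w'$ is the only maximiser, so $\pi(\phi\ga)=w'$. Otherwise $w'$ is not a maximiser, so $\pi(\phi\ga)\neq w'$. This proves the claim.

\medskip\noindent{\bf Step 3.} We conclude.

Since $\Ga_\beta$ acts properly on $\Pp_\beta$, the function $F=\sum_{\phi\in\Ga_\beta}\mathbf 1_{K\cap C_\beta}\circ\phi$ is a weight for $\beta$, and $\mu_\beta(F)=\mu(K\cap C_\beta\cap\{2\ell\leq1\})$. Each $\Ga_\beta$-orbit has at most $\sup F$ elements in $K\cap C_\beta$. The $\Ga_\beta$-orbits of the multicurves $\phi w$ correspond to the $\Ga_w$-orbits of the multicurves $\phi^{-1}\beta$. Hence by Lemma \ref{lem:lattice}, if $K'$ is large enough in terms of $K$, then the terms of \eqref{eq:sort} with $\phi^{-1}\beta\notin K'$ contribute at most $\epsilon n^{h-1}$.

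By Step 2, the other terms of the inner sum in \eqref{eq:sort} add up to the sum in Theorem \ref{theo:equi}, for the weights $G_w\mathbf 1_{K'}$ and $F$ and the complexity $2(n-d(w))$.

The function $i(\cdot,\beta)=2\ell$ is even on the multicurves of the open cone $C_\beta$. So $\omega(\Lambda,y)\subset2\ZZ$ for $y\in O(\beta)$, and $\s_{w,\beta}$ vanishes at odd integers. As it has mean $1$, it does not vanish identically on the even integers. The bound $N_{\ga_0}(n)\ll n^{h-1}$ then shows that $\mu_w(G_w\mathbf 1_{K'})$ stays bounded as $K'$ grows, so $\mu_w(G_w)$ is finite. Letting $K$ and $K'$ exhaust $\Omega'$ and $\Omega_w$, we obtain
\begin{equation}\label{eq:final}
\frac{N_{\ga_0}(n)}{n^{h-1}}=\frac h{2\Vol}\sum_{w\in\mathcal A}\sum_{\beta\in\mathcal B}\mu_w(G_w)\;\mu(C_\beta\cap\{\ell\leq1\})\;\s_{w,\beta}\big(2n-2d(w)\big)+o(1)\,.
\end{equation}

By Lemma \ref{lem:local}, and since $J_{h-1}(2n)/J_{h-1}(n)$ is periodic, each function $n^{h-1}\s_{w,\beta}(2n-2d)$ is a nonnegative periodic function times $J_{h-1}(n-d)$, up to $o(n^{h-1})$. This gives the formula of Theorem \ref{theo:main}, with $D$ the set of the $d(w)$ such that $\mu_w(G_w)>0$.

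For almost every $\lambda$, the maximum of $i(\cdot,\lambda)$ on $A_{\ga_0}$ is attained at a single nonzero element. So $\mu_w(G_w)>0$ for some $w\in\mathcal A$, and the coefficients are not all zero. If $\ga_0$ has no crossing, then this element is $\ga_0$ itself and $d(\ga_0)=0$, so $D=\{0\}$. \qed

{\small
\begin{thebibliography}{DGZZ}
\bibitem[AH]{AH} F.~Arana-Herrera. {\it Effective mapping class group dynamics III: Counting filling closed curves on surfaces.} arXiv:2106.11386.
\bibitem[BFL]{BFL} F.~Baroni, D.~Fisac, M.~Liu. {\it Exact curve counting of given word length on the once-punctured torus.} arXiv:2609.01382.
\bibitem[BK]{BK} J.~Bourgain, A.~Kontorovich. {\it On Zaremba's conjecture.} Ann. of Math. 180 (2014).
\bibitem[Cha]{Cha} M.~Chas. {\it Non-Abelian number theory and the structure of curves on surfaces.} arXiv:1608.02846.
\bibitem[DGZZ]{DGZZ} V.~Delecroix, \'E.~Goujard, P.~Zograf, A.~Zorich. {\it Enumeration of meanders and Masur-Veech volumes.} Forum Math. Pi 8 (2020).
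\bibitem[Erl]{Erl} V.~Erlandsson. {\it A remark on the word length in surface groups.} Trans. Amer. Math. Soc. 372 (2019).
\bibitem[EPS]{EPS} V.~Erlandsson, H.~Parlier, J.~Souto. {\it Counting curves, and the stable length of currents.} J. Eur. Math. Soc. 22 (2020).
\bibitem[ES]{ES} V.~Erlandsson, J.~Souto. {\it Counting curves in hyperbolic surfaces.} Geom. Funct. Anal. 26 (2016).
\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi. {\it Effective counting of simple closed geodesics on hyperbolic surfaces.} J. Eur. Math. Soc. 24 (2022).
\bibitem[FLP]{FLP} A.~Fathi, F.~Laudenbach, V.~Po\'enaru. {\it Travaux de Thurston sur les surfaces.} Ast\'erisque 66--67 (1979).
\bibitem[FL]{FL} D.~Fisac, M.~Liu. {\it Single self-intersection words on the once-punctured torus and their counting.} arXiv:2404.09372.
\bibitem[GM]{GM} F.~Gardiner, H.~Masur. {\it Extremal length geometry of Teichm\"uller space.} Complex Variables Theory Appl. 16 (1991).
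\bibitem[HM]{HM} J.~Hubbard, H.~Masur. {\it Quadratic differentials and foliations.} Acta Math. 142 (1979).
\bibitem[Jan]{Jan} W.~Janssen. {\it Skew-symmetric vanishing lattices and their monodromy groups.} Math. Ann. 266 (1983).
\bibitem[MS]{MS} J.~March\'e, C.-L.~Simon. {\it Valuations on the character variety: Newton polytopes and residual Poisson bracket.} Geom. Topol. 28 (2024).
\bibitem[Mas]{Mas} H.~Masur. {\it Interval exchange transformations and measured foliations.} Ann. of Math. 115 (1982).
\bibitem[MW]{MW} Y.~Minsky, B.~Weiss. {\it Nondivergence of horocyclic flows on moduli space.} J. reine angew. Math. 552 (2002).
\bibitem[Mi1]{Mir08} M.~Mirzakhani. {\it Growth of the number of simple closed geodesics on hyperbolic surfaces.} Ann. of Math. 168 (2008).
\bibitem[Mi2]{Mir16} M.~Mirzakhani. {\it Counting mapping class group orbits on hyperbolic surfaces.} arXiv:1601.03342.
\bibitem[Moo]{Moo} C.~C.~Moore. {\it Ergodicity of flows on homogeneous spaces.} Amer. J. Math. 88 (1966).
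\bibitem[PPS]{PPS} J.~Parkkonen, F.~Paulin, R.~Sayous. {\it Equidistribution of divergent geodesics in negative curvature.} arXiv:2501.03925.
\bibitem[PH]{PH} R.~Penner, J.~Harer. {\it Combinatorics of train tracks.} Ann. of Math. Stud. 125, Princeton Univ. Press, 1992.
\bibitem[Sch]{Sch} W.~M.~Schmidt. {\it Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height.} Duke Math. J. 35 (1968).
\bibitem[Vee]{Vee} W.~Veech. {\it The Teichm\"uller geodesic flow.} Ann. of Math. 124 (1986).
\end{thebibliography}}

\end{document}
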